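\documentclass[12pt]{amsart}

\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fz}{\mathfrak z}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sp}{\operatorname{Sp}}

\title[Fixed points on Schatten classes]
{A sharp fixed point theorem on Schatten classes\\ for the Kazhdan groups of rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
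We prove that the groups $\Sp(n,1)$, $n\ge 2$, and $F_{4(-20)}$ have the fixed point property on the Schatten class $\cS_p$, $1<p<\infty$, if and only if $p\le 4n+2$ and $p\le 22$ respectively. We apply this to perturbations of unitary representations and to summable Fredholm representations.
\end{abstract}

\maketitle

\section{Introduction and main results}

The work of Bader, Furman, Gelander and Monod \cite{BFGM} started a systematic study of isometric actions of Kazhdan groups on Banach spaces. By the Delorme--Guichardet theorem, property (T) amounts to the existence of a fixed point for every continuous affine isometric action on a Hilbert space, see \cite{BHV}. It was shown in \cite{BFGM} that simple Lie groups of higher rank have fixed points on all $L^p$ spaces, $1<p<\infty$. The Kazhdan groups of rank one, $\Sp(n,1)$ and $F_{4(-20)}$, behave differently. Pansu \cite{Pa} found that they act without fixed points on $L^p$ as soon as $p$ exceeds the homogeneous dimension $Q$ of the boundary, see also Cornulier et al \cite{CTV}. Marrakchi and de la Salle \cite{MS} proved that a single critical exponent $p_G\in(2,Q]$ separates the two types of behaviour. They asked for its value, and pointed out that it was not even known whether it tends to infinity with $n$.

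The same problem arises for noncommutative $L^p$ spaces, the basic examples of which are the Schatten classes $\cS_p$. Lavy and Olivier \cite{LO} call the set of good exponents the fixed point spectrum of the group. The Schatten case has its own motivation in $K$-homology, since every $p$-summable Fredholm module produces a cocycle with values in $\cS_p$. With this application in mind, Puschnigg \cite{Pu} proved that in higher rank all such cocycles are trivial. Further results in higher rank are due to Mimura \cite{Mi} and Olivier \cite{Ol}, and all uniformly convex spaces are now covered by the work of Oppenheim \cite{Op} and de Laat--de la Salle \cite{LS}. At the other extreme, a group without property (T) acts without fixed points on every $\cS_p$, because the columns of $\cS_p$ are Hilbert spaces. Among simple Lie groups with finite centre this leaves $\Sp(n,1)$ and $F_{4(-20)}$, up to local isomorphism. For them the range $1<p\le 2$ was treated in \cite{MS}, and as far as we know the spectrum had not been determined for any of these groups.

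In this article we determine it for all of them. Throughout, $G$ stands for $\Sp(n,1)$, $n\ge2$, or $F_{4(-20)}$, and accordingly
$$
Q=4n+2\qquad\text{or}\qquad Q=22 .
$$
Hilbert spaces are complex and separable. We write $\cS_p(\cH)$ for the space of compact operators $T$ on $\cH$ with $\|T\|_{\cS_p}^p=\tr|T|^p<\infty$, and $\cS_p=\cS_p(\ell^2)$. The linear part of an affine isometric action is understood to be complex linear.

\begin{thm}
\label{thm:main}
Let $1<p<\infty$. Every continuous affine isometric action of $G$ on $\cS_p$ has a fixed point if and only if $p\le Q$.
\end{thm}

The two halves of this statement have concrete formulations. Given unitary representations $\pi_1,\pi_2$ of $G$ on $\cH$, put $g\cdot T=\pi_1(g)T\pi_2(g)^{-1}$. A cocycle is a continuous map $b:G\to\cS_p(\cH)$ such that $b(gh)=b(g)+g\cdot b(h)$. It defines the affine action
$$
g\ast T=g\cdot T+b(g).
$$
When $p\ne2$ all the actions in Theorem \ref{thm:main} are of this form, see Lemma \ref{lem:form}.

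\begin{thm}
\label{thm:van}
Let $1<p\le Q$. For any unitary representations $\pi_1,\pi_2$ and any cocycle $b:G\to\cS_p(\cH)$ there exists $T\in\cS_p(\cH)$ such that $b(g)=T-g\cdot T$ for all $g\in G$.
\end{thm}

\begin{thm}
\label{thm:ex}
Let $\pi$ be the quasi-regular representation of $G$ on the $L^2$ space of the boundary of its symmetric space. There is an orthogonal projection $P$ such that, for every $p>Q$,
$$
b(g)=\pi(g)P\pi(g)^{-1}-P
$$
is a cocycle with values in $\cS_p$ whose affine action has no fixed point.
\end{thm}

As a first consequence, unitary representations of $G$ are rigid under perturbations from $\cS_Q$.

\begin{cor}
\label{cor:rig}
Let $1<p\le Q$ and suppose that $\pi_1(g)-\pi_2(g)\in\cS_p(\cH)$ for all $g\in G$. Then $\pi_1=V\pi_2V^{-1}$ for a unitary operator $V$ with $V-I\in\cS_p(\cH)$. This statement is false for every $p>Q$.
\end{cor}

Following \cite{Pu}, a $p$-summable Fredholm representation consists of a $\mathbb Z/2$-graded unitary representation $\pi$ and a bounded odd operator $F$ such that $F^2-I$ and $F-F^*$ belong to $\cS_p$ and $g\mapsto\pi(g)F\pi(g)^{-1}-F$ is continuous with values in $\cS_p$.

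\begin{cor}
\label{cor:fred}
The class in $KK_G(\C,\C)$ of a $Q$-summable Fredholm representation is an integer multiple of the trivial representation. In particular, Kasparov's element $\gamma$ has no $Q$-summable representative.
\end{cor}

\begin{rem}
Theorem \ref{thm:main} does not determine the commutative exponent $p_G$. The two fixed point properties are in fact different: by \cite{Pa} and \cite{MS} the group $G$ acts without fixed points on some $L^Q$ space, whereas it cannot do so on $\cS_Q$.
\end{rem}

Let us compare our proof with earlier work. As in \cite{Pa} and \cite{CTV}, we take the limit of the cocycle along a geodesic and show that its horizontal derivatives vanish. In those papers the linear part is the regular representation, whose coefficients decay fast enough. Here $\pi_1$ and $\pi_2$ need not be tempered. We observe that, in any unitary representation, a vector which has been differentiated sufficiently often along the centre of the Iwasawa $H$-type group behaves as if the representation were tempered (Proposition \ref{prop:spread}). For $p\le Q$ this forces the horizontal derivatives to be concentrated at the origin of the spectrum of the centre. Estimates of Hardy type, deduced from Kostant's theorem, then show that the origin is a removable singularity (Lemma \ref{lem:hardy}). The conclusion resembles the theorem of Janson and Wolff \cite{JW}, according to which the commutator of a nonconstant function with a singular integral on $\R^d$, $d\ge 2$, is never in $\cS_d$. The projection in Theorem \ref{thm:ex} is an analogue of the Szeg\H o projection, whose commutators were studied by Feldman and Rochberg \cite{FR}. For related Fredholm modules on the boundary we refer to Julg \cite{Ju}.

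The paper is arranged as follows. Section \ref{sec:prelim} collects what we need about the groups, their unitary representations and the isometries of $\cS_p$. Theorem \ref{thm:van} is proved in Section \ref{sec:fixed}. In Section \ref{sec:sharp} we prove Theorem \ref{thm:ex} and then deduce Theorem \ref{thm:main} and the corollaries.

\section{Preliminaries on rank one groups}
\label{sec:prelim}

\subsection{The Lie algebra and the symmetric space}
\label{subsec:group}

The group $G$ is connected, simply connected and has no nontrivial finite dimensional unitary representations. Let $K$ be a maximal compact subgroup, with normalised Haar measure $dk$, and let $\fg=\mathfrak k\oplus\fp$ be the Cartan decomposition, with involution $\theta$. We give $\fg$ the usual $\Ad(K)$-invariant inner product, scaled so that the curvature of $G/K$ ranges over $[-4,-1]$. Let $o=eK$ and let $|g|$ be the distance from $o$ to $go$. Fix a unit vector $H\in\fp$ and put $a_r=\exp(rH)$. Then
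$$
\fg=\fg_{-2}\oplus\fg_{-1}\oplus\fg_0\oplus\fg_1\oplus\fg_2,\qquad \Ad(a_r)=e^{jr}\ \text{ on }\fg_j .
$$
Every $g$ can be written as $ka_{|g|}k'$ with $k,k'\in K$, so that $\|\Ad(g)\|=e^{2|g|}$. The subspaces $\fg_1$ and $\fg_{-1}$ generate $\fg$, and hence their exponentials generate $G$.

The algebra $\fg_1\oplus\fg_2$ is of $H$-type, with centre $\fz=\fg_2$, see \cite{CDKR}. With $d=\dim\fp$ and $m=\dim\fz$ we have
$$
(d,m)=(4n,3)\ \text{ or }\ (16,7),\qquad Q=\dim\fg_1+2m=d+m-1 .
$$
For $0\ne z\in\fz$ the elements $z$, $H$, $\theta z$ span a copy of $\mathfrak{sl}_2(\R)$. Therefore $\ad z:\fg_{-1}\to\fg_1$ is bijective and $(\ad z)^2\neq0$ on $\fg_{-2}$, while $(\ad z)^3=0$. By homogeneity,
\begin{equation}
\label{eq:adz}
\big\|(\ad z|_{\fg_{-1}})^{-1}\big\|\le C|z|^{-1},\qquad C^{-1}|z|\le e^{|\exp z|}\le C(1+|z|).
\end{equation}

For $r\ge0$ and $k\in K$ let $t_r(k)=|a_rka_{-r}|$, which is the distance between $a_{-r}o$ and $ka_{-r}o$.

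\begin{lem}
\label{lem:vol}
If $\beta>0$ and $\beta\ne Q$, then
$$
\int_Ke^{-\beta t_r(k)}\,dk\le C_\beta\, e^{-\min(\beta,Q)r},\qquad r\ge0 .
$$
\end{lem}

\begin{proof}
We may assume $r\ge1$. In polar coordinates the volume element of $G/K$ is a multiple of $\sinh^{d-1}s\,\cosh^ms\,ds\,dk$. Let $E_t=\{k:t_r(k)\le t\}$. The points $ka_{-s}o$ with $k\in E_t$ and $r\le s\le r+1$ fill a set of volume at least $ce^{Qr}|E_t|$, which lies in a ball of radius $t+1$. Thus $|E_t|\le\min(1,Ce^{Q(t-r)})$. The integral equals $\beta\int_0^\infty e^{-\beta t}|E_t|\,dt$, and the bound follows.
\end{proof}

\subsection{Decay of matrix coefficients}
\label{subsec:decay}

Let $\pi$ be a unitary representation on $\cH$ and let $\cH^\infty$ be the space of smooth vectors. We abbreviate $d\pi(X)v$ to $Xv$. Fix a basis of $\fg$ made of eigenvectors of $\ad H$, and let $\|v\|_j$ be the sum of the norms $\|Dv\|$ over all monomials $D$ of degree at most $j$ in this basis. Then
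\begin{equation}
\label{eq:sob}
\|\pi(g)v\|_j\le C_je^{2j|g|}\|v\|_j .
\end{equation}

We parametrise the spherical functions $\varphi_s=\varphi_{Q-s}$ of $G$ in such a way that $\varphi_0=1$ and the unitary principal series corresponds to $\operatorname{Re}s=Q/2$. The only information on the unitary dual that we use is the following result from \cite{Ko}.

\begin{thm}[Kostant]
\label{thm:Ko}
The spherical unitary principal series representations of $G$ are irreducible. Every nonconstant positive definite spherical function is of the form $\varphi_s$ with $\operatorname{Re}s=Q/2$ or $m-1\le s\le Q/2$.
\end{thm}

As $m\ge3$, all these functions satisfy $|\varphi_s(g)|\le\varphi_2(g)\le Ce^{-2|g|}$. By decomposing into irreducibles we obtain, for every unitary representation $\sigma$ without nonzero invariant vectors,
\begin{equation}
\label{eq:gap}
\Big\|\int_K\int_K\sigma(kgk')\,dk\,dk'\Big\|\le C_0e^{-2|g|},
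\end{equation}
where $C_0$ depends only on $G$. To pass to arbitrary smooth vectors we use the familiar device of taking a tensor square, compare \cite{CHH}.

\begin{lem}
\label{lem:decay}
There is an integer $l$ such that, if $\pi$ has no nonzero invariant vectors, then
$$
|\langle\pi(g)v,w\rangle|\le Ce^{-|g|}\|v\|_l\|w\|_l,\qquad v,w\in\cH^\infty .
$$
\end{lem}

\begin{proof}
Conjugation by $\pi$ is a unitary representation on $\cS_2(\cH)$. It has no nonzero invariant vector, for such a vector would produce a finite dimensional subrepresentation of $\pi$. Let $v,w$ be unit vectors of $K$-types $\tau,\tau'$, and let $\Pi_v,\Pi_w$ be the projections onto the spans of their $K$-orbits. These are $K$-fixed elements of $\cS_2(\cH)$, of ranks at most $(\dim\tau)^2$ and $(\dim\tau')^2$. By \eqref{eq:gap},
$$
|\langle\pi(g)v,w\rangle|^2\le\tr\big(\pi(g)\Pi_v\pi(g)^{-1}\Pi_w\big)\le C_0e^{-2|g|}\dim\tau\,\dim\tau' .
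$$
For a smooth vector $v$ with isotypic components $v_\tau$ we have $\sum_\tau(\dim\tau)^{1/2}\|v_\tau\|\le C\|v\|_l$ when $l$ is large. Summing over $\tau$ and $\tau'$ gives the lemma.
\end{proof}

\subsection{Isometric actions on Schatten classes}

Arazy \cite{Ar} proved that for $1<p<\infty$, $p\ne2$, every surjective linear isometry of $\cS_p$ has the form $T\mapsto UTV^*$ or $T\mapsto UT^tV^*$, with $U,V$ unitary. We combine this with Bargmann's theorem \cite{Ba}, which says that continuous projective unitary representations of a simply connected semisimple Lie group lift to unitary representations.

\begin{lem}
\label{lem:form}
Let $1<p<\infty$, $p\ne2$. Every continuous linear isometric action of $G$ on $\cS_p$ is given by $g\cdot T=\pi_1(g)T\pi_2(g)^{-1}$ for two unitary representations $\pi_1,\pi_2$.
\end{lem}

\begin{proof}
Since $G$ is generated by squares, no transposition occurs. Thus $g\cdot T=U_gTV_g^*$, and the classes of $U_g$ and $V_g$ define projective representations. If $T$ is the projection onto a line $\C x$, then $(g\cdot T)(g\cdot T)^*$ and $(g\cdot T)^*(g\cdot T)$ are the projections onto $\C U_gx$ and $\C V_gx$. Both projective representations are therefore continuous, and lift to $\pi_1$ and $\pi_2$. The action differs from the one defined by these lifts by a character of $G$, which is trivial.
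\end{proof}

\section{Fixed points up to the homogeneous dimension}
\label{sec:fixed}

In Subsections \ref{subsec:spread} and \ref{subsec:hardy}, $\pi$ is a unitary representation on $\cH$ without nonzero invariant vectors.

\subsection{Spreading of vectors along a geodesic}
\label{subsec:spread}

For $v\in\cH$ let
$$
\Theta(v)=\int_K|\langle\pi(k)v,v\rangle|\,dk .
$$
This quantity is small when the $K$-orbit of $v$ is spread over many dimensions. The Schatten norm enters the argument through the next inequality.

\begin{lem}
\label{lem:trace}
Let $q\ge2$ and let $A\in\cS_q(\cH)$ be a positive operator commuting with $\pi(K)$. Then
$$
\|Av\|\le\|A\|_{\cS_q}\,\Theta(v)^{1/q}\,\|v\|^{1-2/q},\qquad v\in\cH .
$$
\end{lem}

\begin{proof}
Define $E:L^2(K)\to\cH$ by $Ef=\int_Kf(k)\pi(k)v\,dk$. The operator $E^*E$ has kernel $\langle\pi(k')v,\pi(k)v\rangle$, so $\|EE^*\|\le\Theta(v)$ by Schur's test. As $A$ commutes with $\pi(K)$,
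$$
\langle A^qv,v\rangle=\int_K\langle A^q\pi(k)v,\pi(k)v\rangle\,dk=\tr(A^qEE^*)\le\|A\|_{\cS_q}^q\Theta(v).
$$
It remains to apply H\"older's inequality for the spectral measure of $A$, which gives $\|Av\|\le\langle A^qv,v\rangle^{1/q}\|v\|^{1-2/q}$.
\end{proof}

Let us call a vector \emph{outgoing} if it has the form $Z_1\cdots Z_Qw$ with $Z_1,\dots,Z_Q\in\fz$ and $w\in\cH^\infty$.

\begin{prop}
\label{prop:spread}
For $v\in\cH^\infty$ and $r\ge0$ we have
\begin{equation}
\label{eq:slow}
\Theta(\pi(a_{-r})v)\le Ce^{-r}\|v\|_l^2 .
\end{equation}
If $v$ is outgoing, then
\begin{equation}
\label{eq:fast}
\Theta(\pi(a_{-r})v)\le C_v\,e^{-Qr}.
\end{equation}
\end{prop}

\begin{proof}
The function to be integrated over $K$ is
$$
I(k)=|\langle\pi(ka_{-r})v,\pi(a_{-r})v\rangle| .
$$
Lemma \ref{lem:decay} gives $I(k)\le Ce^{-t_r(k)}\|v\|_l^2$, and \eqref{eq:slow} follows from Lemma \ref{lem:vol} with $\beta=1$.

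Now let $v=Z_1\cdots Z_Qw$. Since $\pi(a_{-r})Z=e^{-2r}Z\pi(a_{-r})$ for $Z\in\fz$, we have
$$
I(k)=e^{-4Qr}|\langle D\pi(ka_{-r})w,\pi(a_{-r})w\rangle|,\qquad D=Z_Q\cdots Z_1\,\Ad(k)(Z_1\cdots Z_Q).
$$
Put $t=t_r(k)$. As $G$ is transitive on pairs of points at a given distance, there are $h\in G$ and $k_1,k_2\in K$ with
$$
ka_{-r}=ha_{-t/2}k_1,\qquad a_{-r}=ha_{t/2}k_2 .
$$
The point $ho$ is the midpoint of $ka_{-r}o$ and $a_{-r}o$. The curvature being at most $-1$, comparison with the hyperbolic plane yields $\cosh|h|\,\cosh(t/2)\le\cosh r$. Hence
\begin{equation}
\label{eq:mid}
e^{|h|}\le4e^{r-t/2}.
\end{equation}
With $w_i=\pi(k_i)w$ we can write
$$
I(k)=e^{-4Qr}\big|\big\langle(\Ad(h^{-1})D)\,\pi(a_{-t/2})w_1,\pi(a_{t/2})w_2\big\rangle\big| .
$$
Here $\Ad(h^{-1})D$ is a product of $2Q$ elements of $\fg$, each of norm $O(e^{2|h|})$. By the Poincar\'e--Birkhoff--Witt theorem it is a combination, with coefficients $O(e^{4Q|h|})$, of monomials $D_+D_-$ of degree at most $2Q$, where the factors of $D_+$ lie in $\fg_1\oplus\fg_2$ and those of $D_-$ in $\fg_0\oplus\fg_{-1}\oplus\fg_{-2}$. Now $\Ad(a_{t/2})$ multiplies $D_-$ by a number in $(0,1]$, and $\Ad(a_{-t/2})$ does the same to the formal adjoint $D_+^*$. Consequently
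$$
|\langle D_-\pi(a_{-t/2})w_1,D_+^*\pi(a_{t/2})w_2\rangle|\le\|D_-w_1\|\,\|D_+^*w_2\|\le C\|w\|_{2Q}^2 .
$$
In view of \eqref{eq:mid} we arrive at $I(k)\le C_ve^{-4Qr}e^{4Q|h|}\le C_v'e^{-2Qt}$. Lemma \ref{lem:vol} with $\beta=2Q$ gives \eqref{eq:fast}.
\end{proof}

\begin{cor}
\label{cor:A}
Let $A\in\cS_Q(\cH)$ be a positive operator commuting with $\pi(K)$. Then
\begin{equation}
\label{eq:A1}
\|A\pi(a_{-r})v\|\le C\|A\|_{\cS_Q}e^{-r/Q}\|v\|_l,\qquad v\in\cH^\infty,\ r\ge0,
\end{equation}
and for every outgoing vector $v$
\begin{equation}
\label{eq:A2}
\lim_{r\to\infty}e^r\|A\pi(a_{-r})v\|=0 .
\end{equation}
\end{cor}

\begin{proof}
The first bound follows from Lemma \ref{lem:trace} and \eqref{eq:slow}. Given $\varepsilon>0$, cut the spectrum of $A$ so as to write $A=A_1+A_2$, where both terms are positive and commute with $\pi(K)$, $A_1$ has finite rank and $\|A_2\|_{\cS_Q}\le\varepsilon$. We use Lemma \ref{lem:trace} with $q=2$ for $A_1$ and with $q=Q$ for $A_2$. By \eqref{eq:fast},
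$$
\|A\pi(a_{-r})v\|\le C_v\big(\|A_1\|_{\cS_2}e^{-Qr/2}+\varepsilon e^{-r}\big).
$$
Since $Q>2$, this proves \eqref{eq:A2}.
\end{proof}

\subsection{Estimates of Hardy type on the centre}
\label{subsec:hardy}

Fix a real function $\phi\in C_c^\infty(\fz)$ such that
\begin{equation}
\label{eq:moments}
\int_\fz\phi(z)f(z)\,dz=f(0)\quad\text{for every polynomial $f$ of degree less than $Q$}.
\end{equation}
For $v\in\cH^\infty$ and $R\ge2$ define
$$
v_R=\int_\fz\phi(z)\,\pi(\exp Rz)v\,dz .
$$
This operation localises $v$ to the part of the spectrum of the centre which is at distance about $1/R$ from the origin. The next lemma says that smooth vectors have little mass there, and that the localisation does not increase their derivatives along $\fg_{-1}$ too much. It is here that we use $m\ge3$ again.

\begin{lem}
\label{lem:hardy}
Let $v\in\cH^\infty$, $X\in\fg_{-1}$ and $j\ge 0$. With constants independent of $R$,
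$$
\|v_R\|\le CR^{-1/2},\qquad\|Xv_R\|\le C,\qquad\|v_R\|_j\le CR^{2j}.
$$
\end{lem}

\begin{proof}
The third bound is a consequence of \eqref{eq:adz} and \eqref{eq:sob}. By Lemma \ref{lem:decay} and \eqref{eq:adz}, any $y,y'\in\cH^\infty$ satisfy
\begin{equation}
\label{eq:z1}
|\langle\pi(\exp z)y,y'\rangle|\le C|z|^{-1}\|y\|_l\|y'\|_l .
\end{equation}
For $X'\in\fg_{-1}$ we have $[z,[z,X']]=0$, and so
\begin{equation}
\label{eq:comm}
X'\pi(\exp z)=\pi(\exp z)\big(X'-[z,X']\big).
\end{equation}
By \eqref{eq:adz}, any $Y\in\fg_1$ equals $[z,X']$ for some $X'\in\fg_{-1}$ with $|X'|\le C|Y|/|z|$. Then \eqref{eq:comm} reads $\pi(\exp z)Y=\pi(\exp z)X'-X'\pi(\exp z)$, and \eqref{eq:z1} improves to
\begin{equation}
\label{eq:z2}
|\langle\pi(\exp z)Yy,y'\rangle|\le C|z|^{-2}|Y|\,\|y\|_{l+1}\|y'\|_{l+1}.
\end{equation}

For real $\psi\in C_c^\infty(\fz)$ we have
$$
\Big\|\int_\fz\psi(z)\pi(\exp Rz)y\,dz\Big\|^2=\int_\fz\int_\fz\psi(z)\psi(z')\langle\pi(\exp R(z-z'))y,y\rangle\,dz\,dz' .
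$$
As $m\ge3$, both $|z|^{-1}$ and $|z|^{-2}$ are locally integrable on $\fz$. Hence the right hand side is $O(R^{-1})$ for every smooth $y$, by \eqref{eq:z1}, and it is $O(R^{-2})$ when $y=Yv$ with $Y\in\fg_1$, by \eqref{eq:z2}. The first of these facts gives the bound for $\|v_R\|$. Finally, write $z=\sum_iz_iE_i$ in a basis of $\fz$ and let $Y_i=[E_i,X]\in\fg_1$. By \eqref{eq:comm},
$$
Xv_R=(Xv)_R-R\sum_{i=1}^m\int_\fz z_i\phi(z)\,\pi(\exp Rz)Y_iv\,dz,
$$
and every term on the right is bounded uniformly in $R$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:van}}

Choose $r_0$ with $C_0e^{-2r_0}<1$, where $C_0$ is as in \eqref{eq:gap}, and let $\mu$ be the $K$-biinvariant probability measure on $Ka_{r_0}K$.

\medskip
\noindent\emph{Step 1: reductions.}
Replacing $\cH$ by $\cH\oplus\cH$ and placing $b$ in an off-diagonal corner, we may assume that $\pi_1=\pi_2=\pi$. Write $\cH=\cH_0\oplus\cH_1$, where $\cH_0$ is the space of invariant vectors. The four corresponding corners of $\cS_p(\cH)$ are invariant and can be treated separately.

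On operators from $\cH_0$ to $\cH_0$ a cocycle is a homomorphism into an abelian group, hence zero. On operators from $\cH_0$ to $\cH_1$ the linear action is left multiplication by $\pi(g)$. By \eqref{eq:gap} the map $T\mapsto\int g\ast T\,d\mu(g)$ is a strict contraction of this corner; let $T$ be its fixed point. For $w\in\cH_0$ the affine action $y\mapsto\pi(g)y+b(g)w$ on $\cH_1$ has a fixed point, by property (T). The $\mu$-average of this action has only one fixed point, namely $Tw$. So $Tw$ is fixed by $G$ for every $w$, that is, $g\ast T=T$. The opposite corner is handled by taking adjoints.

From now on we assume that $\pi$ has no nonzero invariant vectors. Take a left $K$-invariant function $\chi\in C_c^\infty(G)$ with integral $1$. The point $\int\chi(g)b(g)\,dg$ is fixed by $K$ and has a smooth orbit map. Moving the origin to it, we may suppose that $b$ is smooth and vanishes on $K$. Let
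$$
\omega(X)=\frac{d}{dt}\Big|_{t=0}b(\exp tX)\in\cS_p(\cH)\subset\cS_Q(\cH),\qquad X\in\fg .
$$
Then $\omega$ is linear, $\omega(\Ad(k)X)=k\cdot\omega(X)$, and $\frac{d}{dt}b(\exp tX)=\exp(tX)\cdot\omega(X)$. For an orthonormal basis $(X_i)$ of $\fg$ put
$$
A=\Big(\sum_i\big(\omega(X_i)^*\omega(X_i)+\omega(X_i)\omega(X_i)^*\big)\Big)^{1/2}.
$$
This operator belongs to $\cS_Q(\cH)$, commutes with $\pi(K)$ and satisfies
\begin{equation}
\label{eq:dom}
\|\omega(X)v\|\le|X|\,\|Av\|,\qquad\|\omega(X)^*v\|\le|X|\,\|Av\| .
\end{equation}

\medskip
\noindent\emph{Step 2: the boundary value of the cocycle.}
We have
$$
b(a_r)v=\int_0^r\pi(a_s)\omega(H)\pi(a_{-s})v\,ds .
$$
By \eqref{eq:dom} and \eqref{eq:A1}, the limit $Uv=\lim_{r\to\infty}b(a_r)v$ exists for $v\in\cH^\infty$, and for all $r\ge0$
\begin{align}
\label{eq:U1}
\|Uv-b(a_r)v\|&\le Ce^{-r/Q}\|v\|_l,\\
\label{eq:U2}
\|Uv\|&\le C\big(r\|v\|+e^{-r/Q}\|v\|_l\big).
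\end{align}
The formula for $g\ast T$ defines an action of $G$ on all linear maps from $\cH^\infty$ to $\cH$. We shall prove that $U$ is fixed by this action, and then that $U\in\cS_p(\cH)$.

For $X\in\fg$ consider the continuous sesquilinear form on $\cH^\infty$ given by
\begin{equation}
\label{eq:B}
B_X(v,w)=\langle\omega(X)v,w\rangle-\langle UXv,w\rangle-\langle Uv,Xw\rangle .
\end{equation}
With $g_t=\exp tX$ we have $\frac{d}{dt}\langle(g_t\ast U)v,w\rangle=B_X(\pi(g_{-t})v,\pi(g_{-t})w)$. Thus $\exp(\R X)$ fixes $U$ whenever $B_X=0$.

If $X\in\fg_j$, then $\exp(tX)a_r=a_r\exp(te^{-jr}X)$, and the cocycle identity gives
$$
b(\exp tX)+\exp(tX)\cdot b(a_r)=b(a_r)+a_r\cdot b(\exp(te^{-jr}X)).
$$
We test this against $v,w\in\cH^\infty$, differentiate at $t=0$ and let $r\to\infty$. The result is
\begin{equation}
\label{eq:Blim}
B_X(v,w)=\lim_{r\to\infty}e^{-jr}\langle\omega(X)\pi(a_{-r})v,\pi(a_{-r})w\rangle,\qquad X\in\fg_j .
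\end{equation}
In particular $B_X=0$ for $X\in\fg_1$.

\medskip
\noindent\emph{Step 3: removing the singularity.}
Let $X\in\fg_{-1}$. It follows from \eqref{eq:Blim}, \eqref{eq:dom} and \eqref{eq:A2} that $B_X(v,w)=0$ if either $v$ or $w$ is outgoing. For arbitrary $v,w\in\cH^\infty$, all derivatives of order $Q$ of the smooth function $z\mapsto B_X(\pi(\exp z)v,w)$ on $\fz$ therefore vanish, so it is a polynomial of degree less than $Q$. By \eqref{eq:moments} we get $B_X(v_R,w)=B_X(v,w)$. The same reasoning applies to the second variable, and hence
$$
B_X(v,w)=B_X(v_R,w_R),\qquad R\ge2 .
$$
We now take $r=Q(2l+3)\log R$ in \eqref{eq:U2}. Together with Lemma \ref{lem:hardy}, this yields
$$
\|Uv_R\|\le CR^{-1/2}\log R,\qquad\|UXv_R\|\le C\log R .
$$
The same lemma gives $\|v_R\|+\|w_R\|\le CR^{-1/2}$ and $\|Xw_R\|\le C$. Inserting these bounds into \eqref{eq:B}, we find
$$
|B_X(v,w)|\le CR^{-1/2}\log R .
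$$
Letting $R\to\infty$ we obtain $B_X=0$. So $U$ is fixed by $\exp\fg_1$ and $\exp\fg_{-1}$, and therefore by $G$.

\medskip
\noindent\emph{Step 4: the fixed point belongs to $\cS_p(\cH)$.}
The linear map $T\mapsto\int g\cdot T\,d\mu(g)$ has norm at most $1$ on $\cS_1(\cH)$ and on the compact operators. On $\cS_2(\cH)$ its norm is less than $1$, by \eqref{eq:gap}. By interpolation its norm on $\cS_p(\cH)$ is less than $1$ as well. Hence $T\mapsto\int g\ast T\,d\mu(g)$ is a strict contraction, and its iterates starting from $0$, which are
$$
T_i=\int_Gb(g)\,d\mu^{\ast i}(g),
$$
converge to some $T\in\cS_p(\cH)$.

On the other hand, $U$ commutes with $\pi(K)$, because it is fixed and $b$ vanishes on $K$. Since $b(ka_rk')=k\cdot b(a_r)$, estimate \eqref{eq:U1} shows that $\|b(g)v-Uv\|\le Ce^{-|g|/Q}\|v\|_l$ for all $g\in G$. By \eqref{eq:gap}, convolution with $\mu$ has norm less than $1$ on $L^2(G)$, so the $\mu^{\ast i}$-measure of any compact set tends to $0$. It follows that $T_iv\to Uv$ for $v\in\cH^\infty$. Thus $T=U$ on $\cH^\infty$, and $g\ast T=T$ for all $g$. This completes the proof of Theorem \ref{thm:van}. \qed

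\section{Sharpness of the exponent and applications}
\label{sec:sharp}

\subsection{A projection of Szeg\H o type: proof of Theorem \ref{thm:ex}}

We identify the boundary of $G/K$ with the unit sphere $\Sigma$ of $\fp\cong\R^d$. It carries the Hopf fibration by great spheres of dimension $m$; the fibre through $H$ is tangent to $\{Y-\theta Y:Y\in\fg_2\}$. Let $\Delta_\Sigma$ be the Laplacian of $\Sigma$, and let $\Delta_V$ and $\nabla_V$ be the Laplacian and the gradient along the fibres. The fibres are totally geodesic, so the two Laplacians commute, see \cite{BB}. Thus $L^2(\Sigma)$ is the orthogonal sum of the finite dimensional $K$-invariant spaces
$$
E_{j,i}=\{f:\ \Delta_\Sigma f=-j(j+d-2)f,\ \ \Delta_Vf=-i(i+m-1)f\}.
$$
We have $E_{j,i}=0$ for $i>j$, since a polynomial of degree $j$ restricts to a polynomial of degree at most $j$ on each fibre. We define $P$ to be the orthogonal projection onto $\bigoplus_{j\ge0}E_{j,j}$. It commutes with $\pi(K)$ and acts continuously on $C^\infty(\Sigma)$.

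For $X\in\fp$ let $x$ denote the function $\xi\mapsto\langle X,\xi\rangle$ on $\Sigma$, and also the operator of multiplication by it. As $x$ is linear both on $\Sigma$ and on each fibre, it maps $E_{j,i}$ into the sum of the four spaces $E_{j\pm1,i\pm1}$. In particular,
\begin{equation}
\label{eq:three}
xE_{j,j}\subset E_{j+1,j+1}\oplus E_{j-1,j-1}\oplus E_{j+1,j-1}.
\end{equation}

\begin{lem}
\label{lem:hankel}
The projections $P$ and $I-P$ have infinite rank, and $(I-P)xP\in\cS_p$ for every $p>Q$.
\end{lem}

\begin{proof}
Let $f$ be a spherical harmonic of degree $j$ on the unit sphere of $\R^e$, with coordinates $x_1,\dots,x_e$. The component of degree $j-1$ of $x_af$ is $\partial_af/(2j+e-2)$, and $\sum_a\|\partial_af\|^2=j(2j+e-2)\|f\|^2$. The squared norms of these components therefore add up to $j\|f\|^2/(2j+e-2)$.

We apply this to a unit vector $f\in E_{j,j}$, first on $\Sigma$ with $e=d$, and then on each fibre with $e=m+1$. Summed over $a=1,\dots,d$, the squared norms of the components of $x_af$ in the three spaces of \eqref{eq:three} turn out to be, respectively,
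$$
1-\frac{j}{2j+m-1},\qquad\frac{j}{2j+d-2},\qquad\delta_j=\frac{j}{2j+m-1}-\frac{j}{2j+d-2}.
$$
Note that $0<\delta_j\le C/j$ for $j\ge1$. Let $\Pi_j$ be the projection onto $E_{j,j}$ and $N_j$ its rank. Computing $\sum_a\|\Pi_{j+1}x_a\Pi_j\|_{\cS_2}^2$ directly and through the adjoints, we get
$$
N_j\,\frac{j+m-1}{2j+m-1}=N_{j+1}\,\frac{j+1}{2j+d},\qquad N_0=1 .
$$
Hence all $N_j$ are positive, and so is $\dim E_{j+1,j-1}$ for $j\ge1$. This proves the first assertion. Moreover $N_{j+1}/N_j=1+(Q/2-1)/j+O(j^{-2})$, so that $N_j\le Cj^{Q/2-1}$ for $j\ge1$. The operator $(I-P)xP$ is the orthogonal sum of maps $E_{j,j}\to E_{j+1,j-1}$ of norm at most $|X|\delta_j^{1/2}$. Therefore
$$
\|(I-P)xP\|_{\cS_p}^p\le C|X|^p\sum_{j\ge1}j^{Q/2-1-p/2},
$$
which is finite for $p>Q$.
\end{proof}

We also need the formula
\begin{equation}
\label{eq:gen}
d\pi(X)=-\tfrac12[\Delta_\Sigma+\Delta_V,x],\qquad X\in\fp,
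\end{equation}
an instance of the spectrum generating relation of Branson et al \cite{BOO}. To check it, let $X=Y-\theta Y$ with $Y\in\fg_j$, $j=1,2$. Modulo the isotropy algebra $\fg_0\oplus\fg_1\oplus\fg_2$ of the boundary point $H$, the element $X$ is congruent to $-(Y+\theta Y)\in\mathfrak k$. So it moves this point with velocity $[H,Y+\theta Y]=jX$. By $K$-equivariance, any $X\in\fp$ generates the vector field $\nabla x+\nabla_Vx$ on $\Sigma$. The two sides of \eqref{eq:gen} are thus real skew-symmetric first order operators with the same principal part, and they must coincide.

The eigenvalues of $-\Delta_\Sigma-\Delta_V$ on $E_{j+1,j-1}$ and on $E_{j,j}$ differ by
$$
(2j+d-1)-(2j+m-2)=d-m+1,
$$
which does not depend on $j$. By \eqref{eq:three} and \eqref{eq:gen} we conclude that, on $C^\infty(\Sigma)$,
$$
[d\pi(X),P]=\frac{d-m+1}{2}\big((I-P)xP+Px(I-P)\big).
$$
Let $p>Q$. By Lemma \ref{lem:hankel} this commutator belongs to $\cS_p$. For $g=ka_rk'$ we have
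$$
b(g)=g\cdot P-P=\int_0^r(ka_s)\cdot[d\pi(H),P]\,ds,
$$
whence $\|b(g)\|_{\cS_p}\le C|g|$. Together with the cocycle identity, this shows that $b$ is continuous with values in $\cS_p$. If $T\in\cS_p$ were a fixed point, $P+T$ would commute with $\pi$, which is irreducible by Theorem \ref{thm:Ko}. Then $P$ would be a compact perturbation of a scalar. This is impossible because $P$ and $I-P$ have infinite rank, and Theorem \ref{thm:ex} is proved. \qed

\subsection{Proofs of Theorem \ref{thm:main} and of the corollaries}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The case $p=2$ is property (T). For the other values $1<p\le Q$ we combine Lemma \ref{lem:form} with Theorem \ref{thm:van}. For $p>Q$ an action without fixed points is provided by Theorem \ref{thm:ex}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rig}]
The map $b(g)=\pi_1(g)\pi_2(g)^{-1}-I$ takes values in $\cS_p(\cH)$ and satisfies the cocycle identity. Its matrix coefficients are continuous, so $g\mapsto(b(g),g)$ is a Borel homomorphism into the Polish group $\cS_p(\cH)\rtimes G$, and hence it is continuous. By Theorem \ref{thm:van} there is $W\in I+\cS_p(\cH)$ with $\pi_1(g)W=W\pi_2(g)$. The spaces $\ker W$ and $\ker W^*$ have the same finite dimension. They are invariant under $\pi_2$ and $\pi_1$ respectively, so these representations are trivial on them. Adding to $W$ an isometry of the first space onto the second, we may assume that $W$ is invertible. Then $V=W(W^*W)^{-1/2}$ has the required properties.

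For $p>Q$ take $\pi$ and $P$ from Theorem \ref{thm:ex}, and let $J=I-2P$, $\pi_1=\pi$, $\pi_2=J\pi J$. Then $\pi_1(g)-\pi_2(g)=[\pi(g),J]J\in\cS_p$. By irreducibility every intertwining operator is a multiple of $J$, and no such operator differs from $I$ by a compact one.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fred}]
We argue as Puschnigg does in higher rank \cite{Pu}. By Theorem \ref{thm:van}, some compact perturbation $F'$ of $F$ commutes with $\pi$. Passing to the odd self-adjoint part, we may assume that $F'$ is odd and self-adjoint. It is invertible on the complement of its kernel, so the class of $(\pi,F)$ is that of the graded finite dimensional representation $\ker F'$, on which $G$ acts trivially. Finally, $\gamma$ restricts to $1$ in the representation ring of $K$ \cite{Ka}, while $\gamma\ne1$ because a noncompact Kazhdan group is not $K$-amenable \cite{JV}. Hence $\gamma$ is not a multiple of $1$.
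\end{proof}

\begin{rem}
It is natural to ask whether Theorem \ref{thm:main} remains true for lattices in $G$. Our proof uses the action of the Lie algebra on $\cH$ itself, and so it does not apply to representations of a lattice which do not extend to $G$.
\end{rem}

\end{document}
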